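\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{\textbf{Remark}}[section]

\newcommand*{\R}{\mathbb{R}}
\newcommand*{\ve}{\varepsilon}
\newcommand*{\cF}{\mathcal{F}}

\begin{document}

\title[An elementary bound for the $n$-th Calder\'on commutator]
{An elementary proof of the $L^2$-boundedness of the $n$-th Calder\'on
commutator on Lipschitz graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof that the $n$-th Calder\'on commutator of a Lipschitz
function $A:\R\to\R$ satisfies $\|T_{A,n}\|_{L^2\to L^2}\le 68\|A'\|_\infty^n$,
and that the same is true of all its truncations. This contains the bound
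$Cn\|A'\|_\infty^n$ that Hern\'andez, Mateu and Prat obtained from the $T1$
theorem, as well as the bound $C\|A'\|_\infty^n$ that they later deduced from
the Coifman--McIntosh--Meyer theorem. Neither of these theorems is used here.
The estimate follows from a three-point inequality for convex functions,
H\"older's inequality and Riesz--Thorin interpolation. The boundedness of the
Cauchy integral on Lipschitz graphs comes out as a corollary.
\end{abstract}

\maketitle

\section{Introduction}

Calder\'on's commutators are the Taylor coefficients of the Cauchy integral on
a Lipschitz graph, and the two objects have a common history. Let
$A:\R\to\R$ be Lipschitz. Up to bounded factors, the Cauchy integral on the
graph of $A$ is
\[
C_Af(x)=\mathrm{p.v.}\int_\R\frac{f(y)}{x-y+i(A(x)-A(y))}\,dy .
\]
Expanding the kernel in a geometric series gives, formally,
$C_A=\sum_{n\ge0}(-i)^nT_{A,n}$, where
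\[
T_{A,n}f(x)=\mathrm{p.v.}\int_\R
\left(\frac{A(x)-A(y)}{x-y}\right)^n\frac{f(y)}{x-y}\,dy .
\]

Calder\'on proved that $T_{A,1}$ is bounded on $L^2(\R)$ \cite{C1}, and later
that $C_A$ is bounded when $\|A'\|_\infty$ is small \cite{C2}. Coifman,
McIntosh and Meyer \cite{CMM} reached all Lipschitz graphs through the bound
$C(1+n)^4\|A'\|_\infty^n$ for the norm of $T_{A,n}$. Shorter proofs for the
Cauchy integral can be found in \cite{CJS,MV}. Christ and Journ\'e \cite{ChJ}
lowered the exponent $4$ to any number greater than $1$. The estimate
\begin{equation}\label{linear}
\|T_{A,n}\|_{L^2\to L^2}\le Cn\|A'\|_\infty^n,\qquad n\ge1,
\end{equation}
was announced in \cite{V2} as joint work of Mateu and Verdera, and is the main
theorem of Hern\'andez, Mateu and Prat in \cite{HMP1}. Their proof symmetrizes
the kernel, compares the result with the case $n=1$, uses a Fourier identity
from \cite{MV}, and concludes with a quantitative form of the $T1$ theorem
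\cite{DJ}.

In a second paper \cite{HMP2}, the same authors removed the factor $n$. There
$T_{A,n}$ is written as an integral of Cauchy operators on rotated Lipschitz
graphs, along a contour adapted to $n$, and the Coifman--McIntosh--Meyer
theorem is applied to each of them. That argument concerns the principal
value, and bounds uniform in $n$ for the truncations are not established.

Both proofs thus rest on a deep theorem about singular integrals. The purpose
of this paper is to prove \eqref{linear}, without the factor $n$ and for all
truncations, with no such input. We do not even assume that the Hilbert
transform $H$ is bounded. The idea is to replace the $n$-th power in the
kernel by an arbitrary convex function $F$ with values in $[0,1]$. Call the
resulting truncated operator $T_F$. One symmetrization shows that
\begin{equation}\label{idea}
\int (T_Fu)^2\,u+2\int (Hu)(T_{F^2}u)\,u\le 12\int u^3
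\qquad\text{for all }u\ge0,
\end{equation}
where $H$ is truncated in the same way. Since $F^2$ is a function of the same
kind as $F$, this inequality bounds the supremum over $F$ of
$\int(T_Fu)^2u$ in terms of its own square root. The $L^3$ estimate, and with
it the $L^2$ estimate, follows in a few lines.

Several ingredients have precedents. Symmetrization over three points is due
to Melnikov \cite{Me}. Its use for $L^2$ estimates, with the triples near the
diagonal set aside as an error, comes from Melnikov and Verdera \cite{MV}; see
also \cite{V1,V2}. The convexity of $t^n$ is used in a factorization related
to our Lemma~\ref{three} in \cite[Lemma 6.2]{HMP1}, where it serves to treat
functions $A$ with extra regularity. For $F=1$, \eqref{idea} is a truncated
version of a well-known consequence of Cotlar's identity for the Hilbert
transform, and the final step by duality and interpolation is as in Cotlar's
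proof of the theorem of M.~Riesz \cite{Co}. Estimating a family of norms in
terms of itself is an idea already present in \cite{C2} and \cite{Mu}. The
contribution of this paper is the pairing of $T_F$ with $T_{F^2}$ in
\eqref{idea}, and the observation that this inequality alone implies
boundedness.

\section{Notation and statement of the main results}

Given a Lipschitz function $A:\R\to\R$, write
\[
Q(x,y):=\frac{A(x)-A(y)}{x-y},\qquad x\ne y,
\]
and, for $n\ge0$ and $\ve>0$,
\[
T_{A,n,\ve}f(x):=\int_{|x-y|>\ve}\frac{Q(x,y)^n}{x-y}\,f(y)\,dy .
\]

\begin{thm}\label{main}
Let $A:\R\to\R$ be Lipschitz and let $n\ge1$. Then
\[
\|T_{A,n,\ve}\|_{L^2\to L^2}\le 68\,\|A'\|_\infty^n
\qquad\text{for every }\ve>0 .
\]
For every $f\in L^2(\R)$ the principal value
$T_{A,n}f=\lim_{\ve\to0}T_{A,n,\ve}f$ exists in $L^2(\R)$, and
$\|T_{A,n}\|_{L^2\to L^2}\le 68\,\|A'\|_\infty^n$.
\end{thm}

We obtain this from a statement in which $n$ does not appear. Suppose that
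$\|A'\|_\infty\le1$, so that $Q$ is symmetric with values in $[-1,1]$. Fix
$\ve>0$, and let $k(t):=1/t$ for $|t|>\ve$ and $k(t):=0$ otherwise. For a
bounded Borel function $F$ on $[-1,1]$, put
\[
T_Ff(x):=\int_\R F(Q(x,y))\,k(x-y)\,f(y)\,dy .
\]
The constant function $F=1$ gives the truncated Hilbert transform, which we
denote by $H$. Let $\cF$ be the set of all convex functions
$F:[-1,1]\to[0,1]$. Note that $1\in\cF$, and that $F^2\in\cF$ whenever
$F\in\cF$.

\begin{thm}\label{convex}
If $\|A'\|_\infty\le1$, $\ve>0$ and $F\in\cF$, then
$\|T_F\|_{L^2\to L^2}\le34$.
\end{thm}

The Coifman--McIntosh--Meyer theorem is a second consequence.

\begin{cor}\label{cauchy}
Let $A:\R\to\R$ be Lipschitz. For every $\ve>0$, the truncation of $C_A$ to
$|x-y|>\ve$ has norm at most $34(1+6\|A'\|_\infty)$ on $L^2(\R)$.
\end{cor}

Section~\ref{secconvex} contains the proof of Theorem~\ref{convex}, which is
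the whole of the argument. Theorem~\ref{main} is read off in
Section~\ref{secmain} and Corollary~\ref{cauchy} in Section~\ref{seccauchy}.
We have not tried to optimize the constants.

A \emph{test function} will mean a bounded measurable function with compact
support. For $1<p<\infty$ and $F\in\cF$, H\"older's inequality gives
$\|T_Ff\|_\infty\le\|k\|_{p'}\|f\|_p<\infty$. By Fatou's lemma, it is therefore
enough to prove $L^p$ bounds for $T_F$ on test functions. For a weight
$w\ge0$ we write $\|g\|_{L^2(w)}^2:=\int|g|^2w$.

Finally, we can always write $A=A(0)+LB$ with $L=\|A'\|_\infty$ and
$\|B'\|_\infty\le1$, and then $T_{A,n,\ve}=L^nT_{B,n,\ve}$. So we assume
$\|A'\|_\infty\le1$ in Sections~\ref{secconvex} and~\ref{secmain}.

\section{Proof of Theorem \ref{convex}: the convex case}\label{secconvex}

For $F\in\cF$, abbreviate $F_{xy}:=F(Q(x,y))$ and define
\[
P(x,y,z):=k(x-y)\,k(x-z)\,\bigl(F_{xy}^2+F_{xy}F_{xz}+F_{xz}^2\bigr).
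\]
Let $S$ be the set of triples $(x,y,z)\in\R^3$ whose three mutual distances
all exceed $\ve$.

\begin{lem}\label{three}
On $S$ we have $P(x,y,z)+P(y,z,x)+P(z,x,y)\le0$.
\end{lem}

\begin{proof}
Since $P$ is symmetric in its last two variables, the sum is symmetric in all
three, and we may assume $x<y<z$. Put $s=y-x$, $t=z-y$, $a=F_{xy}$, $b=F_{yz}$
and $c=F_{xz}$. The sum equals
\[
\frac{a^2+ac+c^2}{s(s+t)}-\frac{a^2+ab+b^2}{st}+\frac{b^2+bc+c^2}{t(s+t)}
=\frac{a+b+c}{st}\left(c-\frac{sa+tb}{s+t}\right).
\]
Indeed, after multiplication by $st(s+t)$, the coefficient of $t$ on each side
is $(a+b+c)(c-b)$ and that of $s$ is $(a+b+c)(c-a)$. Now $a+b+c\ge0$, and the
last factor is nonpositive because $F$ is convex and
\[
Q(x,z)=\frac{s\,Q(x,y)+t\,Q(y,z)}{s+t}.\qedhere
\]
\end{proof}

Integrating this inequality against a positive density gives the following
cubic estimate.

\begin{lem}\label{cubic}
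For every $F\in\cF$ and every test function $u\ge0$,
\[
\|T_Fu\|_{L^2(u)}\le6\,\|u\|_3^{3/2}.
\]
\end{lem}

\begin{proof}
By homogeneity we may assume $\|u\|_3=1$. As $P$ is bounded, Fubini's theorem
gives
\[
\int(T_Fu)^2u+2\int(Hu)(T_{F^2}u)\,u
=\iiint P(x,y,z)\,u(x)u(y)u(z)\,dx\,dy\,dz .
\]
The set $S$ is invariant under permutations of the variables, so by
Lemma~\ref{three} its contribution to the triple integral is at most $0$.
Outside $S$, the function $P$ vanishes unless $|y-z|\le\ve$. Write $y=x-s$ and
$z=x-t$. Then $|P|\le3|k(s)k(t)|\le\frac32(k(s)^2+k(t)^2)$, while
$\int u(x)u(x-s)u(x-t)\,dx\le1$ by H\"older's inequality. Hence the complement
of $S$ contributes at most
\[
\frac32\iint_{|s-t|\le\ve}\bigl(k(s)^2+k(t)^2\bigr)\,ds\,dt
=6\ve\int_\R k^2=12 .
\]
We have shown that
\begin{equation}\label{key}
\int(T_Fu)^2u+2\int(Hu)(T_{F^2}u)\,u\le12\qquad\text{for all }F\in\cF .
\end{equation}
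Taking $F=1$ gives $\|Hu\|_{L^2(u)}\le2$. Now set
\[
M:=\sup_{F\in\cF}\|T_Fu\|_{L^2(u)},
\]
which is finite because $|T_Fu|\le\|u\|_1/\ve$. Since $F^2\in\cF$, the
Cauchy--Schwarz inequality bounds the second term of \eqref{key} by $4M$ in
absolute value. Therefore $M^2\le4M+12$, that is, $M\le6$.
\end{proof}

It remains to separate the function from the weight. Let $f$ and $h$ be real
test functions with $h\ge0$, $\|f\|_3\le1$ and $\|h\|_3\le1$. Put
$u:=\max(f,0)+h$ and $v:=\max(-f,0)+h$. Then $f=u-v$, and both $u$ and $v$
dominate $h$ and have $L^3$ norm at most $2$. By Lemma~\ref{cubic},
\[
\|T_Ff\|_{L^2(h)}\le\|T_Fu\|_{L^2(u)}+\|T_Fv\|_{L^2(v)}
\le12\cdot2^{3/2}<34 .
\]
The supremum of the left-hand side over $h$ is
$\|(T_Ff)^2\|_{3/2}^{1/2}=\|T_Ff\|_3$. Thus
\[
\|T_Ff\|_3\le34\,\|f\|_3
\]
for real $f$. For complex $f$, apply this to $\operatorname{Re}(e^{i\theta}f)$,
take cubes and integrate over $\theta\in[0,2\pi]$.

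The kernel of $T_F$ is antisymmetric, so by duality $T_F$ also has norm at most
$34$ on $L^{3/2}$. By the Riesz--Thorin theorem, its norm on $L^2$ is at most
the geometric mean of its norms on $L^{3/2}$ and $L^3$. This proves
Theorem~\ref{convex}.\qed

\section{Proof of Theorem \ref{main}}\label{secmain}

For $n\ge1$, the functions $F_\pm(t):=\max(\pm t,0)^n$ belong to $\cF$, and
$t^n=F_+(t)+(-1)^nF_-(t)$. Hence Theorem~\ref{convex} gives
\[
\|T_{A,n,\ve}\|_{L^2\to L^2}\le\|T_{F_+}\|_{L^2\to L^2}
+\|T_{F_-}\|_{L^2\to L^2}\le68,
\]
which is the desired estimate. It also holds for $n=0$, since $1\in\cF$.

Any limit of the truncations obeys the same bound. The existence of the limit
is classical, and we include the usual argument for completeness. We show by
induction on $n\ge0$ that $T_{A,n,\ve}f$ converges in $L^2$ as $\ve\to0$, for
every $f\in L^2$. By the uniform bound, at each step it suffices to consider
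$f\in\mathcal C_c^1(\R)$. For $n=0$,
\begin{equation}\label{pv0}
T_{A,0,\ve}f(x)=\int_\ve^\infty\frac{f(x-t)-f(x+t)}{t}\,dt .
\end{equation}
For $n\ge1$, the identity $\partial_yQ=(Q-A'(y))/(x-y)$ and an integration by
parts give
\begin{multline}\label{pvn}
n\bigl[T_{A,n,\ve}f(x)-T_{A,n-1,\ve}(A'f)(x)\bigr]
=Q(x,x-\ve)^nf(x-\ve)\\
-Q(x,x+\ve)^nf(x+\ve)-\int_{|x-y|>\ve}Q(x,y)^nf'(y)\,dy .
\end{multline}
The right-hand sides of \eqref{pv0} and \eqref{pvn} are bounded uniformly in
$x$ and $\ve$, and converge wherever $A$ is differentiable. Outside a fixed
compact set they do not depend on $\ve\in(0,1)$. So they converge in $L^2$ by
dominated convergence. As $A'f\in L^2$, this completes the induction and the
proof of Theorem~\ref{main}.\qed

\begin{rem}
The principal value may equally be taken pointwise. By Cotlar's inequality
\cite[Chapter 5]{Du}, if an operator with a standard Calder\'on--Zygmund kernel
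is bounded on $L^2$, then so is the supremum of the moduli of its truncations.
This applies to $T_{A,n}$ once Theorem~\ref{main} is known. The same induction
then gives convergence almost everywhere for every $f\in L^2$, necessarily to
the same limit.
\end{rem}

\section{Proof of Corollary \ref{cauchy}: the Cauchy integral}\label{seccauchy}

Write $A=A(0)+LB$ with $L=\|A'\|_\infty$ and $\|B'\|_\infty\le1$. The
truncation of $C_A$ is the operator $T_G$ associated with $B$ and
$G(t):=(1+iLt)^{-1}$. With $t_+:=\max(t,0)$, Taylor's formula on $[-1,1]$ reads
\[
G(t)=1-iL\bigl(t_+-(-t)_+\bigr)+\int_0^1G''(s)\,(t-s)_+\,ds
+\int_{-1}^0G''(s)\,(s-t)_+\,ds .
\]
As functions of $t$, the constant $1$ and all the positive parts on the right
belong to $\cF$. Moreover $|G''(s)|=2L^2(1+L^2s^2)^{-3/2}$ has integral at most
$4L$. Theorem~\ref{convex} and Minkowski's inequality give
$\|T_G\|_{L^2\to L^2}\le34(1+2L+4L)$.\qed

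\end{document}
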